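# Failure of the Gidas–Spruck theorem on Carnot groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the Heisenberg group, identities of Jerison–Lee type show that $\Delta u+u^\alpha=0$ has no positive entire solution when $\alpha$ is subcritical, as Gidas and Spruck proved in Euclidean space. We show that this Liouville theorem is false on Carnot groups in general. We construct groups of step three on which bounded positive entire solutions exist for an interval of subcritical exponents, and on which the critical equation has positive solutions of infinite energy. The solutions are constrained minimizers on a quotient whose volume grows, over a range of scales, faster than the homogeneous dimension of the group predicts. We also prove that the subcritical Liouville theorem, wherever it holds, extends to the heat equation. This gives the optimal parabolic Liouville theorem on the Heisenberg group.

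**Contents**

1. Introduction
2. Preparations: Gram matrices and a sharp Nash inequality
3. Proof of Theorem 1.4
4. Theorem 1.7: from the elliptic to the parabolic Liouville theorem

## 1. Introduction

Let $\mathbb G$ be a simply connected nilpotent Lie group. It is a Carnot group of step $k$ if its Lie algebra splits as $\mathfrak g_1\oplus\dots\oplus\mathfrak g_k$, with $[\mathfrak g_1,\mathfrak g_j]=\mathfrak g_{j+1}$ and $\mathfrak g_k\ne0=\mathfrak g_{k+1}$. The dilation $\delta_\mu$ acts on $\mathfrak g_j$ by $\mu^j$, and $Q=\sum_j j\dim\mathfrak g_j$ is the homogeneous dimension. A basis of left-invariant fields in $\mathfrak g_1$ defines a horizontal gradient $\nabla$ and a sub-Laplacian $\Delta$, the sum of the squares of these fields. The basic examples are $\mathbb R^n$ and the Heisenberg group $\mathbb H^n$, which will always carry their standard sub-Laplacians.

In this article $Q\geqslant3$ and $\alpha>1$, and we consider positive smooth solutions of
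$$\Delta u+u^\alpha=0\quad\text{in }\mathbb G. \tag{1.1}$$
The critical exponent is $\alpha_S=\frac{Q+2}{Q-2}$. On the two basic examples the following theorems are known.

**Theorem 1.1** (Gidas–Spruck [11], Ma–Ou [19]). *If $\mathbb G$ is $\mathbb R^n$ or $\mathbb H^n$ and $1<\alpha<\alpha_S$, then (1.1) has no positive solution.*

**Theorem 1.2** (Caffarelli–Gidas–Spruck [5], Catino–Li–Monticelli–Roncoroni [7], Li [16]). *If $\mathbb G$ is $\mathbb R^n$ or $\mathbb H^n$ and $\alpha=\alpha_S$, then every positive solution of (1.1) is an extremal of the Sobolev inequality. In particular, it has finite energy.*

The paper [7] treats $\mathbb H^1$. The paper [16] treats $\mathbb H^n$ for $n\geqslant2$, and reports an independent proof by J.-H. Li, Y.-L. Liu and X.-N. Ma.

The proofs in [7, 16, 19] rest on the divergence identity with which Jerison–Lee [14] classified the solutions of finite energy. Jerison and Lee asked for a general theory that would predict such identities. Ma–Ou–Wu [20] accounted for them on $\mathbb H^n$ by dimensional conservation and invariant tensors, and used new identities to prove Wang's rigidity conjecture on closed CR manifolds. Beyond $\mathbb H^n$, Lin [17] has classified the finite energy solutions on the octonionic Heisenberg group, and Yang [24] the extremals on groups of Heisenberg type.

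Every Carnot group has dilations, a Sobolev inequality with extremals [10], and a Pohozaev identity that singles out $\alpha_S$. Moreover, (1.1) has no positive solution on any Carnot group when $\alpha\leqslant\frac{Q}{Q-2}$ [6]. This raises a question which, to our knowledge, has remained open.

**Question 1.3.** *Do Theorem 1.1 and the finite energy conclusion of Theorem 1.2 hold on every Carnot group?*

Our main theorem answers both parts in the negative. The groups $\mathbb G_{\nu,\ell}$ are written down in Section 2. They have step three and homogeneous dimension $Q=32+(65\nu+68)\ell$.

**Theorem 1.4.** *There are integers $\nu$ and $\ell_0$ with the following property. If $\ell\geqslant\ell_0$ and*
$$\frac{Q+\ell+2}{Q+\ell-2}\leqslant\alpha\leqslant\frac{Q+2}{Q-2},$$
*then (1.1) has a bounded positive smooth solution on $\mathbb G_{\nu,\ell}$. The solution is invariant under left translation by a closed subgroup isomorphic to $\mathbb R^\ell$. In particular, it does not decay at infinity, and $\int u^{\alpha+1}=\infty$.*

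Theorems 1.1 and 1.2 therefore depend on the special structure of the group. An identity of Jerison–Lee type that is strong enough to imply either of them cannot exist on $\mathbb G_{\nu,\ell}$.

**Corollary 1.5.** *Every Carnot group is a direct factor of a Carnot group on which (1.1) has bounded positive solutions for an interval of subcritical exponents. In particular, Theorem 1.1 fails in every step $k\geqslant3$. For these exponents there is no interior a priori bound for positive solutions in a ball.*

**Remark 1.6.** The integers $\nu$ and $\ell_0$ come from compactness arguments and are not computed. Our construction uses an interaction between the first and third layers of the Lie algebra, and it leaves Question 1.3 open in step two.

The second result concerns the equation
$$u_t=\Delta u+u^\alpha. \tag{1.2}$$
In $\mathbb R^n$, Quittner [23] proved that (1.2) has no positive entire solution when $\alpha<\alpha_S$. His proof uses the Giga–Kohn monotonicity formula [12], of which no analogue is known on $\mathbb H^n$. We show that no monotonicity formula is needed. Distances in $\mathbb G\times\mathbb R$ are measured by $d_{CC}(g,g')+|t-t'|^{1/2}$, where $d_{CC}$ is the Carnot–Carathéodory distance.

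**Theorem 1.7.** *Let $\mathbb G$ be a Carnot group and $1<\alpha<\alpha_S$. Assume that (1.1) has no bounded positive solution. Then every positive smooth solution of (1.2) in an open set $\mathcal O\subset\mathbb G\times\mathbb R$ satisfies*
$$u(z)\leqslant C\operatorname{dist}(z,\partial\mathcal O)^{-\frac2{\alpha-1}},$$
*where $C$ depends only on $\Delta$ and $\alpha$. In particular, there is no positive solution in $\mathbb G\times\mathbb R$.*

Together with the theorem of Ma–Ou, this gives the following.

**Corollary 1.8.** *Let $1<\alpha<\frac{n+2}n$. Then (1.2) has no positive solution in $\mathbb H^n\times\mathbb R$, and every positive solution in $\mathbb H^n\times(0,T)$ satisfies*
$$u\leqslant C\big(t^{-\frac1{\alpha-1}}+(T-t)^{-\frac1{\alpha-1}}\big).$$

Both conclusions fail at $\alpha=\frac{n+2}n$, because the Jerison–Lee solutions are stationary.

We now describe the proof of Theorem 1.4. We divide $\mathbb G_{\nu,\ell}$ by a subgroup that is not invariant under dilations. On the quotient, the coefficients of $\Delta$ involve the polynomial $|x|^2-1$ on $\mathbb R^{32}$. A Gaussian in high dimension concentrates near a sphere, so the mean square of this polynomial rises steeply once that sphere passes radius one. Over the corresponding range of scales, the quotient behaves like a space of dimension larger than $Q+\ell$. This creates a well for the subcritical Sobolev quotient, although its infimum is zero. We confine a minimizer to the well by a constraint on a lower Lebesgue norm, and then prove that the constraint is not attained.

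Section 2 measures the well, using Beckner's inequality [2] and a lemma in the style of Fefferman–Phong [8]. Theorem 1.4 is proved in Section 3. Section 4, which is independent of Section 2, proves Theorem 1.7.

## 2. Preparations: Gram matrices and a sharp Nash inequality

In Sections 2 and 3, $m=32$ and $r=m+1$, while $\nu\geqslant1$ and $\ell\geqslant r$ are integers. We fix $\nu$ in Proposition 2.6 and then let $\ell\to\infty$. Constants may depend on $\nu$. They do not depend on $\ell$, except in the compactness and regularity arguments, where $\ell$ is fixed.

The group $\mathbb G=\mathbb G_{\nu,\ell}$ has coordinates $x\in\mathbb R^m$, $(a_i,y_i)\in\mathbb R\times\mathbb R^m$ for $1\leqslant i\leqslant(\nu+1)\ell$, and $z_i\in\mathbb R$ for $1\leqslant i\leqslant\ell$. The product of an unprimed point and a primed point is
$$\big(x+x',\ \ a_i+a_i',\ \ y_i+y_i'+a_i'x,\ \ z_i+z_i'+2x\cdot y_i'+a_i'|x|^2\big).$$
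The fields
$$X_j=\partial_{x_j},\qquad Y_i=\partial_{a_i}+x\cdot\nabla_{y_i}+|x|^2\partial_{z_i}$$
are left-invariant, where terms containing $z_i$ are omitted for $i>\ell$. Their nonzero brackets are
$$[X_j,Y_i]=\partial_{y_{ij}}+2x_j\partial_{z_i},\qquad[X_j,[X_j,Y_i]]=2\partial_{z_i}.$$
So $\mathbb G$ is a Carnot group of step three, in which $x,a,y,z$ have weights $1,1,2,3$. We take $\Delta=\sum X_j^2+\sum Y_i^2$. Then
$$Q=m+(A+3)\ell,\qquad A:=(2m+1)(\nu+1)\geqslant130.$$

Set $r_\nu=r(\nu+1)$, $N=r_\nu\ell$ and $\kappa=\frac2{\pi eN}$. Define a linear map $\Pi:\mathbb G\to\mathbb R^m\times\mathbb R^N$, with values $(x,t)$, by
$$t_i=\sqrt\kappa\,(y_i,\ z_i-a_i)\quad(i\leqslant\ell),\qquad t_i=\sqrt\kappa\,(y_i,\ a_i)\quad(i>\ell).$$
Its fibres are the orbits of the left translations $(a_i,z_i)\mapsto(a_i+c_i,z_i+c_i)$, $c\in\mathbb R^\ell$. Let
$$P(x)=(x,\ |x|^2-1),\qquad P'(x)=(x,\ 1),$$
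and put $P_i=P$ for $i\leqslant\ell$ and $P_i=P'$ for $i>\ell$. Then $\Delta(u\circ\Pi)=(\mathcal Lu)\circ\Pi$, where
$$\mathcal L=\Delta_x+\kappa\sum_i(P_i\cdot\nabla_{t_i})^2.$$
The energy of $\mathcal L$ is
$$\mathcal E(u)=\int_{\mathbb R^{m+N}}\Big(|\nabla_xu|^2+\kappa\sum_i|P_i\cdot\nabla_{t_i}u|^2\Big).$$
Let $\mathcal H$ be the space of real $u\in L^2$ with $\mathcal E(u)<\infty$. Test functions are dense in $\mathcal H$, and the usual chain rule holds. The group $O(\ell)\times O(\nu\ell)$ acts on $t$ by mixing the indices $i\leqslant\ell$ among themselves and the indices $i>\ell$ among themselves. It preserves $\mathcal E$. Functions fixed by this action are called **symmetric**.

For a probability density $F$ on $\mathbb R^m$, define the $r\times r$ **Gram matrices**
$$\Gamma(F)=\int PP^TF,\qquad\Gamma'(F)=\int P'P'^TF.$$
Let $G_{b,s}$ be the Gaussian density with mean $b$ and covariance $s^2I$. The following computation is the source of the counterexample.

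**Lemma 2.1.** *Let $\phi(\rho)=\frac2m\rho^2+(\rho-1)^2$. Then*
$$\det\Gamma'(G_{b,s})=s^{2m},\qquad\det\Gamma(G_{b,s})=s^{2m}\big[\phi(ms^2)+2|b|^2+|b|^4\big].$$

*Proof.* For any $F$, $\det\Gamma'(F)$ is the determinant of the covariance matrix of $F$. This gives the first formula.

In $L^2(G_{b,s})$, the polynomial $R=|x-b|^2-ms^2$ is orthogonal to affine functions, and $\|R\|^2=2ms^4$. We have
$$|x|^2-1=R+2b\cdot x+(ms^2-1-|b|^2).$$
The Gram determinant of $x_1,\dots,x_m$ is $s^{2m}(1+|b|^2/s^2)$. Hence
$$\det\Gamma(G_{b,s})=2ms^4\cdot s^{2m}\Big(1+\frac{|b|^2}{s^2}\Big)+(ms^2-1-|b|^2)^2s^{2m},$$
which is the second formula. ∎

Since $m=32$, we have $\phi(\rho)/\rho^2=\frac1{16}+(1-\frac1\rho)^2$. Thus $\phi(ms^2)\geqslant s^4$, the function $\rho\phi'/\phi$ is bounded, and
$$\phi(\rho)\geqslant20\,\phi(1)\,(\rho/2)^2\qquad\text{for }\rho\geqslant2. \tag{2.1}$$
What matters in (2.1) is that $20>2^4$.

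The next two lemmas compare a general density with Gaussians.

**Lemma 2.2.** *There is $c_0=c_0(m)>0$ with the following property. Let $f\in H^1(\mathbb R^m)$ be real, with $\|f\|_2=1$ and $4s^2\|\nabla f\|_2^2\leqslant m$. Then there is a probability vector $(\mu_b)_{b\in s\mathbb Z^m}$ such that*
$$\int Wf^2\geqslant c_0\sum_b\mu_b\int W\,G_{b,s}$$
*for every nonnegative polynomial $W$ of degree at most four.*

*Proof.* By scaling, let $s=1$. Let $I_b$ be the unit cube centered at $b\in\mathbb Z^m$. Call it good if $\int_{I_b}|\nabla f|^2\leqslant\frac m2\int_{I_b}f^2$. The good cubes carry at least half of $\int f^2$. On a good cube,
$$\int_{I_b}Wf^2\geqslant c\int_{I_b}f^2\cdot\int W\,G_{b,1}.$$
If no such $c>0$ existed, we could translate the cube to the origin, normalize the two factors on the right, and apply Rellich's theorem. This would give a nonzero polynomial $W$ and a nonzero $f$ with $Wf^2=0$ on $I_0$, which is impossible.

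Take $\mu_b$ proportional to $\int_{I_b}f^2$ on good cubes, and zero on the others. ∎

**Lemma 2.3.** *Let $\eta>0$, and let $\nu$ be sufficiently large in terms of $\eta$. If $f\in H^1(\mathbb R^m)$ is real, $\|f\|_2=1$, $\int|x|^4f^2<\infty$ and $4s^2\|\nabla f\|_2^2=m$, then*
$$\det\Gamma(f^2)\,\big(\det\Gamma'(f^2)\big)^\nu\geqslant e^{-\eta}s^{2m(\nu+1)}\phi(ms^2).$$

*Proof.* Let $b$ be the mean of $f^2$. Choose axes that diagonalize its covariance, with eigenvalues $S_j$, and let $K_j=\|\partial_jf\|_2^2$. The uncertainty principle gives $4S_jK_j\geqslant1$. By the AM–GM inequality,
$$\det\Gamma'(f^2)=\prod_jS_j\geqslant\prod_j(4K_j)^{-1}\geqslant s^{2m}. \tag{2.2}$$

We claim that there is $\varepsilon>0$ such that $\det\Gamma'(f^2)\leqslant(1+\varepsilon)s^{2m}$ implies
$$\int R^2f^2\geqslant e^{-\eta/r}\int R^2G_{b,s}\quad\text{for all polynomials }R\text{ of degree at most two}. \tag{2.3}$$
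This statement is invariant under translations, rotations and scaling, so let $b=0$ and $s=1$. Consider a sequence of functions approaching equality in (2.2). Then $4K_j\to1$ and $S_j\to1$, so
$$\int\Big(|\nabla f|^2+\frac14|x|^2f^2\Big)\to\frac m2.$$
The limit is the lowest eigenvalue of $-\Delta_x+|x|^2/4$, which is simple and isolated. Hence $f^2\to G_{0,1}$ in $L^1$. The polynomials $R$ form a finite-dimensional space, so restricting the integrals to a large ball proves (2.3).

If (2.3) holds, then $\Gamma(f^2)\geqslant e^{-\eta/r}\Gamma(G_{b,s})$, and the lemma follows from Lemma 2.1 and (2.2).

Otherwise $\det\Gamma'(f^2)>(1+\varepsilon)s^{2m}$. Lemma 2.2 gives $\Gamma(f^2)\geqslant c_0\sum_{b'}\mu_{b'}\Gamma(G_{b',s})$. Since $\det^{1/r}$ is concave and monotone on positive matrices, $\det\Gamma(f^2)\geqslant c_0^rs^{2m}\phi(ms^2)$. It suffices to take $\nu$ with $(1+\varepsilon)^\nu c_0^r\geqslant1$. ∎

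We use the Fourier transform with kernel $e^{-2\pi\sqrt{-1}(x\cdot\xi+t\cdot\tau)}$. Transforming in $t$ alone turns $-\mathcal L$ into the Schrödinger operators
$$-\Delta_x+W_\tau(x),\qquad W_\tau=4\pi^2\kappa\sum_i(P_i\cdot\tau_i)^2.$$
Let $E(\tau)$ be the bottom of the spectrum of this operator. For $\lambda>0$, set
$$\Sigma_\lambda=\{\tau:E(\tau)\leqslant\lambda\},\qquad\Omega_\lambda=\{\xi:4\pi^2|\xi|^2\leqslant\lambda\}\times\Sigma_\lambda.$$

**Lemma 2.4.** *For $u\in\mathcal H$,*
$$\lambda\int_{\Omega_\lambda^c}|\hat u|^2\leqslant\mathcal E(u). \tag{2.4}$$
*If also $u\in L^\sigma$ with $1\leqslant\sigma<2$, then*
$$\mathcal E(u)\geqslant\lambda\Big[\|u\|_2^2-\big(B_\sigma^{m+N}|\Omega_\lambda|\big)^{\frac2\sigma-1}\|u\|_\sigma^2\Big]. \tag{2.5}$$
*Here $B_\sigma$ depends only on $\sigma$, $B_1=1$, and $B_\sigma\to2/e$ as $\sigma\to2$.*

*Proof.* For $\tau\notin\Sigma_\lambda$, use $-\Delta_x+W_\tau\geqslant\lambda$. For $\tau\in\Sigma_\lambda$, use $-\Delta_x+W_\tau\geqslant-\Delta_x$. This gives (2.4).

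Let $\sigma'$ be the conjugate exponent, and define $B_\sigma$ by $B_\sigma^{2/\sigma-1}=\sigma^{1/\sigma}/\sigma'^{1/\sigma'}$. The Babenko–Beckner inequality [2] states that
$$\|\hat u\|_{\sigma'}^2\leqslant B_\sigma^{(m+N)(2/\sigma-1)}\|u\|_\sigma^2.$$
Hölder's inequality on $\Omega_\lambda$ now gives (2.5). The limit of $B_\sigma$ follows by expanding at $\sigma=2$. ∎

We need two estimates for $|\Omega_\lambda|$. The first is rough, but uniform in $\lambda$. Set
$$Q'=Q-\ell=m+(A+2)\ell,\qquad\chi=\frac{Q'}{Q'-2}.$$

**Proposition 2.5.**

1. *$|\Omega_\lambda|\leqslant C^\ell\lambda^{Q'/2}$ for all $\lambda>0$.*
2. *$\|u\|_{2\chi}^2\leqslant C\mathcal E(u)$ for all $u\in\mathcal H$, with $C$ independent of $\ell$.*
3. *If $2<q<2\chi$, the symmetric functions in $\mathcal H$ embed compactly in $L^q$.*

*Proof.* (1) Let $s^2=m/(8\lambda)$. If $\tau\in\Sigma_\lambda$, some normalized real $f$ satisfies $\int(|\nabla f|^2+W_\tau f^2)\leqslant2\lambda$. By Lemma 2.2, there is $b\in s\mathbb Z^m$ with
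$$\int W_\tau G_{b,s}\leqslant2\lambda/c_0.$$
For fixed $b$, this inequality defines an ellipsoid in $\mathbb R^N$. The unit ball of $\mathbb R^N$ has volume at most $(2\pi e/N)^{N/2}$, and $\kappa N$ is constant. By Lemma 2.1, the volume of the ellipsoid is at most
$$(C\lambda)^{N/2}\,s^{-m(\nu+1)\ell-2\ell}\,\big(1+|b/s|^4\big)^{-\ell/2}.$$
Summing over $b$ gives $|\Sigma_\lambda|\leqslant C^\ell\lambda^{(A+2)\ell/2}$, and (1) follows.

(2) Suppose that $u$ vanishes outside a set of measure $v$. Apply (2.5) with $\sigma=1$ and with $\lambda$ defined by $C^\ell\lambda^{Q'/2}v=\frac12$. This gives
$$\|u\|_2^2\leqslant Cv^{2/Q'}\mathcal E(u).$$
We now use the truncation method of [1]. It suffices to treat bounded $u$. Let $v_j=|\{|u|>2^j\}|$ and $u_j=\min\{(|u|-2^j)_+,2^j\}$. Then $4^jv_{j+1}\leqslant Cv_j^{2/Q'}\mathcal E(u_j)$. Multiply by $4^{(\chi-1)j}$ and sum over $j\in\mathbb Z$. The finite quantity $\Theta=\sum_j4^{\chi j}v_j$ satisfies
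$$4^{-\chi}\Theta\leqslant C\Theta^{2/Q'}\mathcal E(u).$$
Since $\int|u|^{2\chi}\leqslant4^\chi\Theta$, this proves (2).

(3) As in Lions [18], we use symmetry to control infinity. Let $u_j\rightharpoonup0$ in $\mathcal H$, with $u_j$ symmetric. We first show that $\int u_j^2$ over a ball of fixed radius tends to zero as the center $(x,t)$ tends to infinity, uniformly in $j$.

When $|t|\to\infty$, the symmetry group produces arbitrarily many disjoint copies of the ball, which gives the claim. When $t$ stays bounded and $|x|\to\infty$, apply Hardy's inequality in the $\ell$ variables $t_i\cdot P/|P|$, $i\leqslant\ell$, with $x$ and the complementary variables fixed. It gives
$$\int\frac{|P(x)|^2}{|t|^2}u_j^2\leqslant C\mathcal E(u_j),$$
and the claim follows because $|P(x)|\geqslant|x|$.

Together with weak convergence, the claim shows that $k*u_j\to0$ uniformly for every $k\in C_c^\infty$. By density, the same holds for every $k\in L^2$. Take $k$ with $\hat k=\mathbf 1_{\Omega_\lambda}$, which is possible by (1). By (2.4), $\|u_j-k*u_j\|_2^2\leqslant C/\lambda$. Since $\lambda$ is arbitrary, $u_j\to0$ in measure. The sequence is bounded in $L^2$ and in $L^{2\chi}$, so it tends to zero in $L^q$. ∎

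The second estimate identifies the exponential rate in $\ell$. For $\rho>0$, define
$$V(\rho)=-r_\nu\log\frac{264}\rho+m(\nu+1)\log\frac\rho m+\log\phi(\rho).$$
Thus
$$V(\rho)=\text{const}+A\log\rho+\log\phi(\rho). \tag{2.6}$$
In effect, a function with Rayleigh quotient $520/\rho$ must occupy a volume of about $e^{\ell V(\rho)/2}$.

**Proposition 2.6.** *Let $\eta=\frac1{20}$. There is $\nu$ such that, for every $\rho>0$ and $\lambda=520/\rho$,*
$$\limsup_{\ell\to\infty}\frac2\ell\log\big[(2/e)^N|\Omega_\lambda|\big]\leqslant-V(\rho)+\eta.$$

*Proof.* Put
$$T=4\pi^2\kappa\sum_{i\leqslant\ell}\tau_i\tau_i^T,\qquad T'=4\pi^2\kappa\sum_{i>\ell}\tau_i\tau_i^T.$$
Then $W_\tau=P^TTP+P'^TT'P'$. Let $\mathcal K$ be the set of pairs of positive definite matrices $(T,T')$ for which the bottom of the spectrum is at most $\lambda$. This set does not depend on $\ell$. The Wishart integration formula [21, Theorem 2.1.14] gives
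$$|\Sigma_\lambda|=\frac{w_\ell\,w_{\nu\ell}}{(4\pi^2\kappa)^{N/2}}\int_{\mathcal K}(\det T)^{\frac{\ell-r-1}2}(\det T')^{\frac{\nu\ell-r-1}2}\,dT\,dT'.$$
Here $w_k$ is $\pi^{rk/2}$ divided by the multivariate gamma function of order $r$ at $k/2$. By Stirling's formula, $w_k=(2\pi e/k)^{rk/2}e^{o(k)}$.

The integral is finite for $\ell=r$, by Proposition 2.5(1). For larger $\ell$, it is at most this finite value times $\big(\sup_{\mathcal K}\det T\,(\det T')^\nu\big)^{(\ell-r)/2}$. Inserting the value of $\kappa$, we find that the upper limit in the proposition is at most
$$r_\nu\log r_\nu+\sup_{\mathcal K}\log\big[\det T\,\big(\det(T'/\nu)\big)^\nu\big]. \tag{2.7}$$

Let $(T,T')\in\mathcal K$. The potential is confining, so there is a normalized ground state $f$. Write $K=\|\nabla f\|_2^2$, $\Gamma=\Gamma(f^2)$ and $\Gamma'=\Gamma'(f^2)$. Then
$$\operatorname{tr}(T\Gamma)+\operatorname{tr}(T'\Gamma')\leqslant\lambda-K.$$
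Apply the AM–GM inequality to the eigenvalues of $T\Gamma$ and of $\nu$ copies of $T'\Gamma'/\nu$:
$$\det T\,\big(\det(T'/\nu)\big)^\nu\leqslant\Big(\frac{\lambda-K}{r_\nu}\Big)^{r_\nu}\frac1{\det\Gamma\,(\det\Gamma')^\nu}.$$

Write $K=\theta\lambda$ with $0<\theta<1$, and let $\theta_0=\frac{32}{65}$. Then $(1-\theta_0)\lambda=264/\rho$ and $m^2/(4K)=\rho\theta_0/\theta$. By Lemma 2.3 with $\eta/2$ in place of $\eta$, the quantity (2.7) is at most
$$-V(\rho)+\frac\eta2+\sup_{0<\theta<1}\left\{(\nu+1)\Big[r\log\frac{1-\theta}{1-\theta_0}+m\log\frac\theta{\theta_0}\Big]+\log\frac{\phi(\rho)}{\phi(\rho\theta_0/\theta)}\right\}.$$
The last logarithm is at most $C(m)|\log(\theta/\theta_0)|$, uniformly in $\rho$. The square bracket is negative except at $\theta_0$. It behaves like $m\log\theta$ as $\theta\to0$, and it tends to $-\infty$ as $\theta\to1$. Hence the supremum is at most $\eta/2$ when $\nu$ is large. ∎

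**From now on, $\nu$ is fixed as in Proposition 2.6, and $\eta=\frac1{20}$.** The last lemma provides a test function at the scale $\rho=1$.

**Lemma 2.7.** *Let $f=G_{0,s}^{1/2}$ with $s^2=1/m$. There is a positive symmetric $g\in\mathcal H$ such that $\mathcal E(g)=520\|g\|_2^2$ and, for all $p>0$,*
$$\int g^p=\Big(\int f^p\Big)\Big(\frac2{ep}\Big)^{N/2}e^{\ell V(1)/2}.$$

*Proof.* Let $\Gamma_i=\int P_iP_i^Tf^2$ and $a=264\pi e$, and take
$$g=f(x)\exp\Big(-\frac a2\sum_it_i^T\Gamma_i^{-1}t_i\Big).$$
Gaussian integration gives
$$\frac{\mathcal E(g)}{\|g\|_2^2}=\|\nabla f\|_2^2+\frac{\kappa aN}2=256+264.$$
It also gives $\int g^p=(\int f^p)\big(\frac{2\pi}{ap}\big)^{N/2}\prod_i(\det\Gamma_i)^{1/2}$. Now apply Lemma 2.1. ∎

## 3. Proof of Theorem 1.4

Write $\alpha=\frac{d+2}{d-2}$, so that $Q\leqslant d\leqslant Q+\ell$. Set
$$\varepsilon=\frac2{d-2},\qquad q=\alpha+1=2+2\varepsilon,\qquad\beta=\frac3A.$$
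Since $d>Q'$, we have $2<q<2\chi$. We minimize $\mathcal E$ over the symmetric $u\in\mathcal H$ that satisfy
$$\int|u|^q=1,\qquad\int|u|^{2(1-\beta)}\leqslant e^{\ell\beta V(2)/2}. \tag{3.1}$$
The main point is that the second inequality is strict at a minimizer. In this section, $o(1)$ refers to $\ell\to\infty$ and is uniform in $d$.

**Step 1. Existence of a minimizer.**

Let $\tilde g=g/\|g\|_q$, with $g$ as in Lemma 2.7. That lemma gives
$$\frac2\ell\log\int\tilde g^{\,2(1-\beta)}=\beta V(1)+r_\nu\Big(\log\frac1{1-\beta}-\beta\Big)+o(1)\leqslant\beta\big(V(1)+r_\nu\beta\big)+o(1).$$
We have $r_\nu\beta<3<A\log2<V(2)-V(1)$. So $\tilde g$ satisfies (3.1) for large $\ell$.

Since $1-\frac2q=\frac2d$ and $\log\frac q2=\frac2d+O(d^{-2})$, Lemma 2.7 also gives
$$\log\frac{\|g\|_2^2}{\|g\|_q^2}=\frac\ell dV(1)+o(1).$$
Therefore the infimum $S$ of $\mathcal E$ under (3.1) satisfies
$$\log S\leqslant\log520+\frac\ell dV(1)+o(1). \tag{3.2}$$

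The constraints bound the $L^2$ norm by interpolation. By Proposition 2.5(3) and Fatou's lemma, there is a minimizer $u$. Replacing $u$ by $|u|$, we may assume $u\geqslant0$. By Proposition 2.5(2), $S>0$.

**Step 2. An inequality for powers of the minimizer.**

For $-\varepsilon\leqslant\gamma\leqslant\beta$, let
$$n_\ell(\gamma)=\frac2\ell\log\int u^{2(1-\gamma)}.$$
This function is finite and convex, and $n_\ell(-\varepsilon)=0$. For $0<\gamma<\frac12$ and $\delta>0$, put
$$w_{\gamma,\delta}=(u+\delta)^{1-\gamma}-\delta^{1-\gamma},\qquad c(\gamma)=\frac{1-2\gamma}{(1-\gamma)^2}.$$
Then $w_{\gamma,\delta}\in\mathcal H$, and $w_{\gamma,\delta}$ increases to $u^{1-\gamma}$ as $\delta\downarrow0$. We claim that
$$c(\gamma)\,\mathcal E(w_{\gamma,\delta})\leqslant S\,e^{\frac\ell2n_\ell(\gamma-\varepsilon)}\qquad\text{if }\gamma\leqslant\beta+\varepsilon. \tag{3.3}$$

Let $\psi=(u+\delta)^{-2\gamma}$, and consider $u(1-\zeta\psi)$, normalized in $L^q$, for small $\zeta>0$. At $\zeta=0$, the logarithmic derivative of its $L^{2(1-\beta)}$ norm is
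$$\int\psi u^q-\frac{\int\psi u^{2(1-\beta)}}{\int u^{2(1-\beta)}}.$$
This is strictly negative by Chebyshev's integral inequality. Indeed, $\psi$ is a strictly decreasing function of $u$, we have $q>2(1-\beta)$, and $u$ is not a multiple of an indicator function, since $\mathcal E(u)>0$.

The variation is therefore admissible, and minimality gives
$$\mathcal E(u,u\psi)\leqslant S\int\psi u^q\leqslant S\int u^{q-2\gamma}.$$
The derivative of $u\mapsto u(u+\delta)^{-2\gamma}$ is at least $(1-2\gamma)(u+\delta)^{-2\gamma}$. Hence $\mathcal E(u,u\psi)\geqslant c(\gamma)\mathcal E(w_{\gamma,\delta})$, which proves (3.3).

**Step 3. Passage to the limit when the constraint is attained.**

Suppose that equality holds in the second condition of (3.1) for a sequence of $\ell\to\infty$ and corresponding values of $d$. We may assume
$$d/\ell\to D\in[A+3,A+4].$$
Along this sequence, $n_\ell(\beta)=\beta V(2)$.

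We first bound the slope of $n_\ell$ near $\beta$. Define $\gamma_*$ by $(1-\gamma_*)\chi=1-\beta$. Then $\gamma_*-\varepsilon=\beta-\omega$, where
$$\omega=\frac2{d-2}-\frac{2(1-\beta)}{Q'},\qquad\ell\omega\to\frac2D-\frac{2(1-\beta)}{A+2}>0.$$
The limit is positive because $(1-\beta)D<A+1$. Apply Proposition 2.5(2) to $w_{\gamma_*,\delta}$, use (3.2) and (3.3), and let $\delta\to0$. We obtain
$$\frac{n_\ell(\beta)}\chi\leqslant n_\ell(\beta-\omega)+\frac C\ell.$$
Since $1-1/\chi=O(1/\ell)$, it follows that $n_\ell(\beta)-n_\ell(\beta-\omega)\leqslant C\omega$.

By convexity, for $0\leqslant\gamma\leqslant\beta-\omega$,
$$\beta V(2)-C(\beta-\gamma)\leqslant n_\ell(\gamma)\leqslant\gamma V(2)+o(1).$$
A subsequence therefore converges locally uniformly on $(0,\beta)$ to a convex function $n$. The two bounds show that
$$\lim_{\gamma\uparrow\beta}n(\gamma)=\beta V(2),\qquad h:=\lim_{\gamma\uparrow\beta}n'(\gamma)\in[V(2),\infty), \tag{3.4}$$
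where the second limit is taken over points of differentiability.

**Step 4. The contradiction.**

Fix $\gamma\in(0,\beta)$ at which $n$ is differentiable, and let $w=u^{1-\gamma}$. Take any $\rho>0$ with
$$V(\rho)-\eta>n(\gamma)+(1-\gamma)n'(\gamma). \tag{3.5}$$
For $\sigma<2$ close to $2$, let $\gamma_\sigma=\gamma+(1-\frac\sigma2)(1-\gamma)$, which lies in $(\gamma,\beta)$. Then
$$\lim_{\ell\to\infty}\frac2\ell\log\frac{\|w\|_\sigma^2}{\|w\|_2^2}=\frac2\sigma n(\gamma_\sigma)-n(\gamma).$$
After division by $\frac2\sigma-1$, the right side tends to $n(\gamma)+(1-\gamma)n'(\gamma)$ as $\sigma\to2$. Also $B_\sigma\to2/e$, and $N/\ell$ is constant. By Proposition 2.6 and (3.5), we can fix $\sigma$ so close to $2$ that, with $\lambda=520/\rho$,
$$\big(B_\sigma^{m+N}|\Omega_\lambda|\big)^{\frac2\sigma-1}\frac{\|w\|_\sigma^2}{\|w\|_2^2}\to0\qquad\text{as }\ell\to\infty.$$

Apply (2.5) to $w_{\gamma,\delta}$, use (3.3), and let $\delta\to0$. This gives
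$$c(\gamma)\,\frac{520}\rho\,(1-o(1))\leqslant S\exp\Big(\frac\ell2\big[n_\ell(\gamma-\varepsilon)-n_\ell(\gamma)\big]\Big).$$
The functions $n_\ell$ are convex and $n$ is differentiable at $\gamma$, so their difference quotients converge to $n'(\gamma)$. Since $\ell\varepsilon/2\to1/D$, (3.2) yields
$$n'(\gamma)-V(1)\leqslant D\log\rho-D\log c(\gamma). \tag{3.6}$$

The function $V$ is continuous and increases to infinity on $[1,\infty)$. By (3.4), there is $\rho>2$ with
$$V(\rho)=\beta V(2)+(1-\beta)h+\eta.$$
Every larger value of $\rho$ satisfies (3.5) when $\gamma$ is close to $\beta$. Passing to the limit in (3.6), we obtain for this $\rho$ the upper bound
$$h-V(1)\leqslant(A+4)\log\rho-D\log c(\beta). \tag{3.7}$$

We now bound $h-V(1)$ from below. By (3.4) and (2.6),
$$h-V(2)\geqslant(1-\beta)\big(h-V(2)\big)=V(\rho)-V(2)-\eta\geqslant A\log\frac\rho2-\eta.$$
Since $\beta A=3$, it follows that
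$$h-V(\rho)=\beta\big(h-V(2)\big)-\eta\geqslant3\log\frac\rho2-2\eta.$$
By (2.1) and (2.6),
$$V(\rho)-V(1)\geqslant A\log\rho+\log20+2\log\frac\rho2.$$
Add the last two inequalities and compare with (3.7):
$$\log\frac{20}{16}+\log\frac\rho2\leqslant2\eta-D\log c(\beta). \tag{3.8}$$

Finally, $c(\beta)=1-9/(A-3)^2$. Since $A\geqslant130$,
$$-D\log c(\beta)\leqslant\frac{9(A+4)}{A(A-6)}<\frac1{10}.$$
So the right side of (3.8) is less than $0.2$, while the left side exceeds $\log\frac54>0.22$. This is a contradiction.

Hence there is $\ell_0$ such that, for all $\ell\geqslant\ell_0$ and all $d\in[Q,Q+\ell]$, the second inequality in (3.1) is strict at the minimizer.

**Step 5. The solution on $\mathbb G$.**

Fix such $\ell$ and $d$. We may now vary $u$ by any symmetric test function and renormalize in $L^q$. Averaging an arbitrary test function over $O(\ell)\times O(\nu\ell)$ shows that
$$-\mathcal Lu=Su^\alpha$$
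in the weak sense.

Testing with $u\min\{u,k\}^{p-2}$, using Proposition 2.5(2) and letting $k\to\infty$ gives
$$\|u\|_{p\chi}^p\leqslant Cp\int u^{p+\alpha-1}\qquad(p\geqslant2).$$
Since $q<2\chi$, Moser iteration starting from $p=2$ shows that $u$ is bounded.

Thus $U=S^{1/(\alpha-1)}\,u\circ\Pi$ is a bounded, nonnegative, nonzero distributional solution of (1.1) on $\mathbb G$. It is Hölder continuous by Folland's estimates [9]. It is superharmonic, so it is positive by the mean value inequality [4, Chapter 5]. The estimates of [9] then show that it is smooth.

By construction, $U$ is constant on the fibres of $\Pi$, which are the orbits of a subgroup isomorphic to $\mathbb R^\ell$. Hence $U$ does not decay, and $\int_{\mathbb G}U^{\alpha+1}=\infty$ by Fubini's theorem. Theorem 1.4 is proved. ∎

*Proof of Corollary 1.5.* Let $\mathbb G_1$ be a Carnot group of homogeneous dimension $Q_1$, and take $\ell>\max\{\ell_0,Q_1\}$. Regard $U$ as a function on $\mathbb G_{\nu,\ell}\times\mathbb G_1$ that is independent of the second factor. The exponents $\frac{d+2}{d-2}$ with $Q+Q_1<d\leqslant Q+\ell$ are subcritical on the product. If $\mathbb G_1$ has step $k\geqslant3$, so does the product. Finally, the functions $\mu^{2/(\alpha-1)}U\circ\delta_\mu$ are entire solutions whose values at the identity tend to infinity with $\mu$. ∎

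## 4. Theorem 1.7: from the elliptic to the parabolic Liouville theorem

In this section $\mathbb G$ is any Carnot group satisfying the hypothesis of Theorem 1.7, and $t$ denotes time. The ball $B_R(z)\subset\mathbb G\times\mathbb R$ has measure $cR^{Q+2}$. Set
$$\sigma=\frac{4\alpha}{\alpha-1}-Q-2,\qquad M=u^{\frac{\alpha-1}2},\qquad I(z,R)=\int_{B_R(z)}u_t^2.$$
The condition $\alpha<\alpha_S$ says exactly that $\sigma>0$. The quantity $R^\sigma I(z,R)$ is invariant under the scaling of (1.2), and $u^{\alpha+1}=M^{Q+\sigma}$.

The idea of extracting a steady state from the smallness of $u_t$ appears in [12, 23], and the rescaling below is the doubling argument of [22]. We combine these with a covering of the superlevel sets of $M$. A related covering is used for the critical elliptic equation in [16].

**Lemma 4.1.** *There is $K\geqslant1$ with the following property. If $u$ is a positive solution near the closure of $B_{K/\lambda}(z)$ and $M(z)\geqslant\lambda$, then*
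$$I(z,K/\lambda)\geqslant K^{-1}\lambda^\sigma.$$

*Proof.* By scaling, let $\lambda=1$. If the lemma fails, there are solutions $u_k$ with $M(z_k)\geqslant1$ and $I(z_k,k)<1/k$.

Maximize $M(z)\big(k-\operatorname{dist}(z,z_k)\big)$ over the closure of $B_k(z_k)$. Let $z_k'$ be a maximum point and $M_k=M(z_k')$. Then $M_k\geqslant1$, and $M\leqslant2M_k$ on $B_{k/(2M_k)}(z_k')\subset B_k(z_k)$.

Translate $z_k'$ to the origin and rescale by $M_k$. We obtain uniformly bounded solutions $v_k$ on $B_{k/2}(0)$ with
$$v_k(0)=1,\qquad\int_{B_{k/2}(0)}(\partial_tv_k)^2\leqslant\frac{M_k^{-\sigma}}k\to0.$$
By the interior estimates for $\partial_t-\Delta$ [3], a subsequence converges locally uniformly. The limit is a bounded, nonnegative, nonzero solution that is independent of $t$. As in Step 5 of Section 3, it is positive and smooth. This contradicts the hypothesis. ∎

*Proof of Theorem 1.7.* Fix an open set $\mathcal O'\Subset\mathcal O$ and a ball $B_{8R}(z)\subset\mathcal O'$. Until the last paragraph, balls without a stated center are centered at $z$.

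Let $\lambda\geqslant K/R$. Choose a maximal $2K/\lambda$-separated subset of $\{M\geqslant\lambda\}\cap B_{2R}$. The balls of radius $K/\lambda$ about its points are disjoint and lie in $B_{3R}$. By Lemma 4.1, there are at most $K\lambda^{-\sigma}I(z,3R)$ of them. Hence
$$|\{M\geqslant\lambda\}\cap B_{2R}|\leqslant C\lambda^{-Q-2-\sigma}I(z,3R).$$
Let $L\geqslant K$. Integrate this estimate over $\lambda\geqslant L/R$, and use the trivial bound on the set $\{M<L/R\}$. Since $u^{\alpha+1}=M^{Q+\sigma}$, we get
$$R^{-2}\int_{B_{2R}}u^{\alpha+1}\leqslant CL^{-2}I(z,3R)+C_LR^{-\sigma}. \tag{4.1}$$

Next take a cutoff function $\psi$ supported in $B_{2R}$, with $\psi=1$ on $B_R$ and $|\nabla\psi|^2+|\psi_t|\leqslant CR^{-2}$. Multiplying (1.2) by $u_t\psi^4$ and by $u\psi^2$, and integrating by parts, gives
$$\int u_t^2\psi^4\leqslant CR^{-2}\int_{B_{2R}}\big(|\nabla u|^2\psi^2+u^{\alpha+1}\big),$$
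$$\int|\nabla u|^2\psi^2\leqslant C\int_{B_{2R}}\big(u^{\alpha+1}+R^{-2}u^2\big).$$
Since $R^{-2}u^2\leqslant u^{\alpha+1}+R^{-Q-\sigma}$, these inequalities and (4.1) yield
$$I(z,R)\leqslant CL^{-2}I(z,3R)+C_LR^{-\sigma}, \tag{4.2}$$
where $C$ does not depend on $L$.

Let
$$\Theta=\sup\{R^\sigma I(z,R):B_{8R}(z)\subset\mathcal O'\}.$$
This is finite, because $u$ is smooth near the closure of $\mathcal O'$ and $\sigma>0$. The ball $B_{3R}(z)$ is covered by a bounded number of balls $B_{R/2}(z')$ with $z'\in B_{3R}(z)$, and each of these is admissible in the definition of $\Theta$. So (4.2) gives $\Theta\leqslant CL^{-2}\Theta+C_L$. Choosing $L$ large, we obtain a bound for $\Theta$ that depends on neither $u$ nor $\mathcal O'$.

Finally, suppose that $B_{8R}(z)\subset\mathcal O'$ and $M(z)\geqslant K/R$. By Lemma 4.1,
$$K^{-1}M(z)^\sigma\leqslant I(z,R)\leqslant CR^{-\sigma}.$$
Hence $M(z)\leqslant C/R$ in every case. Exhausting $\mathcal O$ proves the estimate. If $\mathcal O=\mathbb G\times\mathbb R$, letting $R\to\infty$ gives $u=0$, so there is no positive entire solution. ∎

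Corollary 1.8 follows from Theorems 1.1 and 1.7.

## References

[1] D. Bakry, T. Coulhon, M. Ledoux and L. Saloff-Coste, Sobolev inequalities in disguise, *Indiana Univ. Math. J.* 44 (1995).

[2] W. Beckner, Inequalities in Fourier analysis, *Ann. of Math.* 102 (1975).

[3] M. Bramanti and L. Brandolini, Schauder estimates for parabolic nondivergence operators of Hörmander type, *J. Differential Equations* 234 (2007).

[4] A. Bonfiglioli, E. Lanconelli and F. Uguzzoni, *Stratified Lie Groups and Potential Theory for their Sub-Laplacians*, Springer, 2007.

[5] L. Caffarelli, B. Gidas and J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, *Comm. Pure Appl. Math.* 42 (1989).

[6] I. Capuzzo Dolcetta and A. Cutrì, On the Liouville property for sublaplacians, *Ann. Scuola Norm. Sup. Pisa Cl. Sci.* 25 (1997).

[7] G. Catino, Y. Y. Li, D. D. Monticelli and A. Roncoroni, A Liouville theorem in the Heisenberg group, arXiv:2310.10469.

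[8] C. Fefferman, The uncertainty principle, *Bull. Amer. Math. Soc.* 9 (1983).

[9] G. B. Folland, Subelliptic estimates and function spaces on nilpotent Lie groups, *Ark. Mat.* 13 (1975).

[10] N. Garofalo and D. Vassilev, Regularity near the characteristic set in the non-linear Dirichlet problem and conformal geometry of sub-Laplacians on Carnot groups, *Math. Ann.* 318 (2000).

[11] B. Gidas and J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, *Comm. Pure Appl. Math.* 34 (1981).

[12] Y. Giga and R. V. Kohn, Characterizing blowup using similarity variables, *Indiana Univ. Math. J.* 36 (1987).

[14] D. Jerison and J. M. Lee, Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem, *J. Amer. Math. Soc.* 1 (1988).

[16] J. Li, Classification of positive entire solutions of the CR Yamabe equation on the Heisenberg group, arXiv:2608.10642.

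[17] D. Lin, Classification of finite energy positive solutions to Yamabe-type equation on the fifteen dimensional octonionic Heisenberg group, arXiv:2609.17072.

[18] P.-L. Lions, Symétrie et compacité dans les espaces de Sobolev, *J. Funct. Anal.* 49 (1982).

[19] X.-N. Ma and Q. Ou, A Liouville theorem for a class semilinear elliptic equations on the Heisenberg group, *Adv. Math.* 413 (2023).

[20] X.-N. Ma, Q. Ou and T. Wu, Jerison-Lee identities and semi-linear subelliptic equations on CR manifolds, arXiv:2311.16428.

[21] R. J. Muirhead, *Aspects of Multivariate Statistical Theory*, Wiley, 1982.

[22] P. Poláčik, P. Quittner and Ph. Souplet, Singularity and decay estimates in superlinear problems via Liouville-type theorems. II: Parabolic equations, *Indiana Univ. Math. J.* 56 (2007).

[23] P. Quittner, Optimal Liouville theorems for superlinear parabolic problems, *Duke Math. J.* 170 (2021).

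[24] Z. Yang, Extremals and stability for the Folland-Stein inequality on H-type groups, arXiv:2609.30531.
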